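# Nesterov's dynamics in high dimension: avoidance of traps without noise, and the threshold energy of spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** The equation $\ddot x+\frac\alpha t\dot x+\nabla F(x)=0$, which models Nesterov's accelerated gradient method, is studied for non-convex functions of a large number $N$ of variables. The trajectory starts at rest from a random point and receives no noise afterwards. When $F$ contains a Gaussian polynomial of even degree, however small, the trajectory is shown to reach an approximate local minimum in a time that does not depend on $N$. Two consequences are drawn. On the pure spherical $p$-spin glass with $p$ even, the energy converges to the Cugliandolo–Kurchan threshold $-2\sqrt{(p-1)/p}$ as $N\to\infty$ and then $t\to\infty$, for every $\alpha>0$. On an arbitrary smooth function, Nesterov's method with a fixed random quadratic regularizer finds an approximate local minimum in a dimension-free number of iterations. The proofs rest on a deterministic bound on the volume of the initial points that are trapped by a non-autonomous equation. This bound requires neither a limiting equilibrium nor a spectral gap.

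## 1. Introduction

Given $\alpha>0$ and a smooth non-convex function $F$ on $\mathbb R^N$, consider the equation
$$\ddot x+\frac\alpha t\,\dot x+\nabla F(x)=0,\qquad x(0)=x_0,\quad \dot x(0)=0 .$$
It was studied in [6], and for $\alpha=3$ it is the continuous-time limit [22] of Nesterov's method [16]. The time it takes to reach a point with a small gradient does not depend on $N$. Such a point can however be a trap, at which a positive fraction of the eigenvalues of the Hessian are negative. We ask whether a random choice of $x_0$ is enough to leave these traps, again in a time that does not depend on $N$.

The standard test case is the pure spherical $p$-spin glass. Its critical points are traps at all energies above the threshold $-E_\infty$, where $E_\infty=2\sqrt{(p-1)/p}$. Cugliandolo and Kurchan [7] predicted that relaxation ends exactly at this level. Sellke [21] proved it for the Langevin dynamics at low temperature, using the thermal noise to leave the traps. Bounds on the time needed without noise are left open in [21, 23]. For momentum methods, our knowledge comes from the numerical integration of mean-field equations [20].

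We answer the question for Nesterov's dynamics, whenever the landscape contains a Gaussian term of even degree (Th. 3.3). This determines the limiting energy of the even $p$-spin models (Th. 3.6). It also gives a dimension-free guarantee for Nesterov's method on arbitrary smooth functions (Cor. 3.5).

The proof compares two quantities. Along a slow trajectory that stays among traps up to time $T$, the map $x_0\mapsto x(T)$ multiplies volumes by $e^{cNT}$. On the other hand, only $e^{o(T)N}$ distinguishable slow trajectories end near a given point. Hence few initial points are trapped. The difficulty is that the Hessian changes along the trajectory, so that an expansion gained at one time could be undone later. Both estimates are reduced to counting the small eigenvalues of a Schrödinger operator in the time variable. The Gaussian term controls this count along all paths at once.

**Paper organization.** Section 2 states the deterministic volume estimate. Section 3 applies it to random landscapes. Their proofs are given in Sections 4 and 5.

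**Notations.** The Euclidean, operator and Hilbert–Schmidt norms are $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_{\rm HS}$. The volume of the unit ball of $\mathbb R^N$ is $\omega_N$. For a path $y$ on an interval $I$, we set $\|y\|_I=\sup_I(|y|+|\dot y|)$. For a symmetric matrix $A$ with eigenvalues $\lambda_i$, we set
$$\kappa(A)=\frac1N\sum_i\sqrt{\max(-\lambda_i,0)} .$$
Note that $|\kappa(A)-\kappa(A')|\le\|A-A'\|^{1/2}$. Following [21], a point is an *$\varepsilon$-approximate local minimum* if the gradient has norm at most $\varepsilon$ and the Hessian has at most $\varepsilon N$ eigenvalues below $-\varepsilon$. The second condition holds when $\kappa\le\varepsilon^{3/2}$. An event holds *with overwhelming probability* (w.o.p.) if its probability is at least $1-e^{-cN}$ for all $N\ge N_0$, where $c>0$ and $N_0$ depend only on the numerical parameters that have been fixed.

## 2. Avoidance of Traps

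### 2.1 A general ODE and its linearization

Nothing is random in this section. We fix $\alpha>0$ and $K,M\ge1$.

**Assumption 2.1.** The set $\Omega\subset\mathbb R^N$ is a closed ball centered at the origin, of radius at most $K$. The function $F$ is $C^2$ on $\Omega$, and $\nabla^2F$ is bounded by $K$ and $K$-Lipschitz in operator norm.

In order to cover motion on a sphere, we allow for a scalar multiplier $\mu$:
$$\ddot x+\frac\alpha t\,\dot x+\nabla F(x)+\mu(t)\,x=0,\qquad \dot x(0)=0. \tag{2.1}$$
A solution $(x,\mu)\in C^2([0,T],\Omega)\times C^1([0,T],\mathbb R)$ is called *admissible* if
$$|\dot x|,\ |\ddot x|,\ |\mu|\le K\qquad\text{and}\qquad|\dot\mu|\le K|\dot x| .$$
It is called *$\theta$-slow* if $\int_0^T(|\dot x|^2+|\ddot x|^2)\,dt\le\theta^2T$. Its *Hessian* is
$$H(t)=\nabla^2F(x(t))+\mu(t)\,\mathrm{Id} .$$

A *block* is an interval $I=[a,b]$ with integers $0\le a<b$. Let $m_I$ be the probability measure on $I$ proportional to $t^\alpha dt$. Let $D_I$ be the self-adjoint operator on $L^2(m_I)$ defined by the form $\int|\dot y|^2dm_I$ with the condition $y(b)=0$. Its domain contains the $C^2$ functions with $\dot y(a)=y(b)=0$, on which $D_Iy=-\ddot y-\frac\alpha t\dot y$. We let it act coordinatewise on $\mathbb R^N$-valued functions.

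For a continuous function $H$ with values in the symmetric matrices, the operator $\mathcal L_I(H)=D_I-H$ has a discrete spectrum $(\lambda_j)$. We count its small eigenvalues by
$$w_I(H,r)=\sum_j\frac{r^2}{\lambda_j^2+r^2}.$$

**Definition 2.2.** Let $\eta\in(0,1)$. A pair $(x,\mu)$ on $[0,T]$ is *$(M,\eta)$-non-resonant* if its Hessian satisfies
$$w_I(H,r)\le M N|I|^2r^{1/4}\qquad\text{for all blocks } I\subset[0,T]\text{ and all } r\in[\eta,1].$$

### 2.2 The volume estimate

**Theorem 2.3.** *For every $\varepsilon>0$ there exist $\theta>0$ and $T_0$, depending only on $(\alpha,K,M,\varepsilon)$, with the following property. For every integer $T\ge T_0$ there exist $\eta\in(0,1)$ and $N_0$, depending only on these parameters and on $T$, such that the following holds for $N\ge N_0$ under Assumption 2.1.*

*Let $\mathcal X$ be the set of admissible, $\theta$-slow and $(M,\eta)$-non-resonant pairs on $[0,T]$ that satisfy*
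$$\int_0^T\kappa(H(t))\,dt\ge\varepsilon T .$$
*Then the $\eta$-neighborhood of $\{x(0):(x,\mu)\in\mathcal X\}$ has volume at most $e^{-\varepsilon NT/2}\,\omega_N$.*

**Remark 2.4.** A trajectory in $\mathcal X$ may have length $\theta T$. It need not stay near one critical point, and its stable and unstable directions may be exchanged many times.

### 2.3 Related works

In fixed dimension, avoidance of traps goes back to Pemantle [19] and to Brandière and Duflo [5] for noisy algorithms. For randomly initialized methods it follows from stable manifold theorems [13]. See [8, 17] for momentum methods and [15] for a non-autonomous version. These theorems give no dimension-free time, and gradient descent can need a time exponential in $N$ to leave all saddles [9].

Th. 2.3 is in the spirit of the volume lemma of Bowen and Ruelle [4] and of Yomdin's comparison between volume growth and entropy [26]. Here the hyperbolicity is not uniform, and the dependence on $N$ has to be tracked. The link between growth rates and eigenvalue counts is the formula of Thouless [24]. The use of matrix Riccati equations at complex energy is classical, see [12].

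## 3. Random Landscapes

### 3.1 General result

Let $g\in(\mathbb R^N)^{\otimes p}$ have independent standard Gaussian entries, and set
$$h_p(x)=N^{-1/2}\langle g,x^{\otimes p}\rangle,\qquad F=f+\sigma h_p .$$
On the unit sphere, $h_p$ is the $p$-spin Hamiltonian divided by $N$. We fix $\alpha,\sigma>0$ and $L\ge1$.

**Assumption 3.1.** The point $x_0$ is independent of $g$, and one of the following holds.

- **(E)** $p=2$. The set $\Omega$ is a closed centered ball with radius in $[1,L]$. The point $x_0$ is uniform on the unit ball, and $\mu\equiv0$.
- **(S)** $p\ge2$ is even. The set $\Omega$ is the closed unit ball. The point $x_0$ is uniform on the unit sphere, and $\mu=|\dot x|^2-\langle x,\nabla F(x)\rangle$.

Moreover, $f\in C^2(\mathbb R^N)$ is deterministic. On $\Omega$, we have $|\nabla f|\le L$, and $\nabla^2f$ is bounded by $L$ and $L$-Lipschitz.

Eq. (2.1) with $x(0)=x_0$ is equivalent to
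$$\dot x(t)=-\int_0^t(u/t)^\alpha\big(\nabla F(x(u))+\mu(u)x(u)\big)\,du, \tag{3.1}$$
which has a unique maximal $C^2$ solution by the contraction principle. In case (S), the function $q=|x|^2-1$ solves $\ddot q+\frac\alpha t\dot q+2\mu q=0$ with zero initial data. Thus $x$ stays on the sphere. We write $\operatorname{grad}F$ and $\operatorname{Hess}F$ for the Euclidean derivatives in case (E), and for the Riemannian ones in case (S).

**Proposition 3.2.** *Let Assumption 3.1 hold and let $K\ge1$. There exists $M=M(\alpha,K,L,\sigma,p)$ such that for each integer $T\ge1$ and each $\eta\in(0,1)$, the following holds w.o.p. Every admissible pair on $[0,T]$, with $x$ on the unit sphere in case (S), is $(M,\eta)$-non-resonant.*

It is essential that $M$ does not depend on $T$ or $\eta$. Together with Th. 2.3, this gives our main result.

**Theorem 3.3.** *Let Assumption 3.1 hold. For every $\varepsilon>0$ there exists $T_*=T_*(\varepsilon,\alpha,L,\sigma,p)$ such that for each $T\ge T_*$, the following holds w.o.p. If $x$ stays in $\Omega$ up to time $T$, then*
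$$\frac1{\log T}\int_1^T\Big(|\dot x|^2+|\operatorname{grad}F(x)|^2+\kappa(\operatorname{Hess}F(x))\Big)\frac{dt}t\le\varepsilon .$$

**Remark 3.4.** The condition on $\Omega$ is automatic in case (S). By conditioning, $f$ may be random and independent of $(g,x_0)$, provided that its bounds hold w.o.p. The theorem therefore covers every finite spherical mixture with at least one even term, with or without a planted signal. The $2+3$ and $3+4$ models are examples.

### 3.2 Application to Nesterov's method

Given a function $f$, draw once and for all the convex quadratic regularizer in
$$F(x)=f(x)+\sigma\big(2|x|^2+h_2(x)\big).$$
Its convexity holds w.o.p., see Section 5.4. Starting from $y_0=x_0$ uniform on the unit ball, run
$$x_{k+1}=y_k-\tau^2\nabla F(y_k),\qquad y_{k+1}=x_{k+1}+\frac k{k+3}(x_{k+1}-x_k).$$

**Corollary 3.5.** *For all $\varepsilon>0$ and $L\ge1$, there exist $\sigma,\tau>0$ and an integer $k_*$, depending only on $(\varepsilon,L)$, with the following property. Let $f\in C^2(\mathbb R^N)$ be nonnegative, with $f(0)\le L$, and let $\nabla^2f$ be bounded by $L$ and $L$-Lipschitz. Then w.o.p. one of $x_0,\dots,x_{k_*}$ is an $\varepsilon$-approximate local minimum of $f$.*

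### 3.3 Application to the spherical $p$-spin model

**Theorem 3.6.** *Let $p\ge2$ be even and $\alpha>0$. Consider case (S) with $F=h_p$. For every $\varepsilon>0$ there exists $T_*=T_*(\varepsilon,\alpha,p)$ such that w.o.p.*
$$\sup_{t\ge T_*}h_p(x(t))\le-E_\infty+\varepsilon .$$
*Moreover, for each fixed $t\ge T_*$, w.o.p.*
$$|h_p(x(t))+E_\infty|\le\varepsilon\qquad\text{and}\qquad|\dot x(t)|\le\varepsilon .$$

Thus the accelerated dynamics neither stalls above the threshold nor goes below it. The scope of these results is limited in three ways.

- Purely odd models, such as $F=h_3$, are not covered. Evenness is used only in Eq. (5.3).
- The proof uses that the weight $t^\alpha$ grows polynomially. It does not apply to constant friction or to the gradient flow.
- The times are independent of $N$, but we claim no efficient dependence on $\varepsilon$.

### 3.4 Related works

The closest work is [21]. It shows that the low-temperature Langevin dynamics reaches, in dimension-free time, the energy of an approximate local minimum of any smooth function on the sphere. Earlier bounds [3] gave a fraction of the threshold. The noise is essential to the argument of [21], see Remark 1.5 there. The perturbed accelerated method of [11] controls all eigenvalues of the Hessian, but it injects noise repeatedly and its running time grows with $\log N$.

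Sarao Mannelli and Urbani [20] derived mean-field equations for Nesterov's method on spin glasses, non-rigorously. They observed numerically that momentum speeds up the dynamics without improving the recovery threshold of a spiked model. Th. 3.6 proves a statement of this kind for the energy. Its lower bound on the energy is an application of the hardness theorem of Huang and Sellke [10]. The upper bound is the new part.

Prop. 3.2 is an estimate of Wegner's type [25]. The estimates of [1, 18] concern a single Gaussian matrix or independent Gaussian blocks, whereas here the same matrix acts at all times. Our integration by parts is a finite-$N$ relative of the free Fisher information arguments of [2, 14]. Obtaining uniformity from concentration at speed $N^2$ is an idea used by Subag [23].

## 4. Proofs for Section 2

In this section, $C$ and $c$ are positive constants that depend only on $(\alpha,K,M)$, unless a subscript indicates more.

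### 4.1 Preliminaries

For $\lambda\ge0$, the eigenvalues $\nu_k$ of the scalar operator $D_I$ satisfy
$$\#\{k:\nu_k\le\lambda\}\le C|I|(1+\sqrt\lambda), \tag{4.1}$$
with $C$ depending only on $\alpha$. Indeed, by Neumann bracketing it suffices to consider the intervals $[k,k+1]$. For $k\ge1$, the weight varies by a factor of at most $2^\alpha$. For $k=0$, the nonzero Neumann eigenvalues are the squares of the zeros of the Bessel function $J_{(\alpha+1)/2}$.

In particular the resolvent of $\mathcal L_I(H)$ is trace class, and
$$w_I(H,r)=r\operatorname{Im}\operatorname{Tr}(\mathcal L_I(H)-ir)^{-1}. \tag{4.2}$$

**Lemma 4.1.** *Let $J=[k,k+1]$ be a block, and let $y\in C^2(J,\mathbb C^N)$ solve $\ddot y+\frac\alpha t\dot y+Ay=e$, where $\|A(t)\|\le3K$ and $|e(t)|\le\bar e$. If $k=0$, assume that $\dot y(0)=0$. Then*

i) $\|y\|_J\le C\,(|y(k)|+|\dot y(k)|+\bar e)$;

ii) $\|y\|_J\le C\big(\int_{k+1/2}^{k+1}|y|^2dt\big)^{1/2}+C\bar e$.

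*Proof.* Put $n=|y|+|\dot y|$. We claim that $n(t)\le C(n(t')+\bar e)$ for all $t,t'\in J$. Away from $t=0$ the coefficients are bounded, and this is Gronwall's lemma, run forward or backward. Near zero, we use $\dot y(t)=\int_0^t(u/t)^\alpha(e-Ay)\,du$. It gives
$$|y(t)-y(0)|+|\dot y(t)|\le\tfrac12|y(0)|+\bar e$$
on an interval $[0,c]$. The claim follows, and so does i).

On $J'=[k+\frac12,k+1]$, for every $\zeta>0$, we have the interpolation inequality
$$\|y\|_{J'}\le C_\zeta\|y\|_{L^2(J')}+\zeta\sup_{J'}|\ddot y| .$$
It follows from the scalar case by pairing with unit vectors, so $C_\zeta$ does not depend on $N$. Since $|\ddot y|\le Cn+\bar e$ on $J'$, the last term can be absorbed for small $\zeta$. The claim then gives ii). ∎

Given an admissible pair and $z\in\mathbb C$, let $Y(t;z)$ be the matrix solution of
$$\ddot Y+\frac\alpha t\dot Y+(H+z)Y=0,\qquad Y(0)=\mathrm{Id},\quad\dot Y(0)=0 .$$
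It is entire in $z$. The integral form of the equation gives $\|Y(t;z)\|\le\cosh(t\sqrt{2K+|z|})$.

Take the inner product to be antilinear in its first argument. For $y=Y(\cdot\,;z)u$, differentiation shows that
$$t^\alpha\operatorname{Im}\langle y(t),\dot y(t)\rangle=-\operatorname{Im}z\int_0^ts^\alpha|y(s)|^2ds . \tag{4.3}$$
Hence $Y(t;z)$ is invertible when $\operatorname{Im}z\ne0$.

### 4.2 Growth of the Jacobian

**Lemma 4.2.** *Let $T\ge1$ be an integer, and let $(x,\mu)$ be admissible, $\theta$-slow and $(M,\eta)$-non-resonant. Then for $\eta\le\rho\le\delta\le1$,*
$$\frac1N\log|\det Y(T;i\rho)|\ge\int_0^T\kappa(H)\,dt-CT\delta^{1/8}-C_\delta(\theta T+1+\log T).$$

*Proof.* **(a) The energy $i\delta$.** Write $Y=Y(\cdot\,;i\delta)$ and $P=\dot YY^{-1}$. Let $Q=\sqrt{-H-i\delta}$, with the principal branch. The matrix $Q$ is normal. The eigenvalue $q$ that corresponds to an eigenvalue $\lambda$ of $H$ satisfies
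$$|q|\le C,\qquad \operatorname{Re}q\ge\sqrt{\max(-\lambda,0)},\qquad\operatorname{Re}q\ge c\delta,\qquad-\operatorname{Im}q\ge c\delta .$$
The last two bounds follow from $\operatorname{Re}q\operatorname{Im}q=-\delta/2$.

By (4.3), $\operatorname{Im}\langle v,Pv\rangle\le0$ for all $v$. Therefore
$$\|(P+Q)^{-1}\|\le C/\delta,\qquad\|(P+Q)^{-1}P\|=\|\mathrm{Id}-(P+Q)^{-1}Q\|\le C/\delta .$$
The function $Q$ is Lipschitz, and $Q\dot Q+\dot QQ=-\dot H$ almost everywhere. Thus
$$\dot Q=-\int_0^\infty e^{-sQ}\dot He^{-sQ}ds,\qquad\|\dot Q\|\le C\|\dot H\|/\delta\le C|\dot x|/\delta .$$

The matrix $P$ solves $\dot P=Q^2-P^2-\frac\alpha tP$. Since $2(Q^2-P^2)=(Q+P)(Q-P)+(Q-P)(Q+P)$, we have
$$\operatorname{Tr}[(P+Q)^{-1}(Q^2-P^2)]=\operatorname{Tr}(Q-P).$$
Using also $\frac d{dt}\log|\det Y|=\operatorname{Re}\operatorname{Tr}P$, we obtain
$$\begin{aligned}\frac d{dt}\log|\det((P+Q)Y)|&=\operatorname{Re}\operatorname{Tr}Q+\operatorname{Re}\operatorname{Tr}\Big[(P+Q)^{-1}\Big(\dot Q-\frac\alpha tP\Big)\Big]\\&\ge N\kappa(H)-C_\delta N\Big(|\dot x|+\frac1t\Big).\end{aligned} \tag{4.4}$$

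We now bound the boundary terms. Let $y=Yu$ and let $k\ge1$ be an integer. By (4.3) and Lem. 4.1-ii),
$$|y(k)|\,|\dot y(k)|\ge2^{-\alpha}\delta\int_{k-1/2}^k|y|^2dt\ge c\delta\,\|y\|_{[k-1,k]}^2 .$$
Hence $|y(k)|\ge c\delta\|y\|_{[k-1,k]}$. This gives $\|Y(1)^{-1}\|\le C/\delta$ and $\|P(T)\|\le C/\delta$. Integrating (4.4) over $[1,T]$ and using $\int_0^T|\dot x|\le\theta T$, we get
$$\frac1N\log|\det Y(T;i\delta)|\ge\int_0^T\kappa(H)\,dt-C_\delta(\theta T+1+\log T). \tag{4.5}$$

**(b) An eigenvalue count that is linear in $T$.** We claim that
$$w_{[0,T]}(H,r)\le CNTr^{1/8}\qquad(\eta\le r\le1). \tag{4.6}$$
Let $\ell=\lfloor r^{-1/8}\rfloor$. Split $[0,T]$ into blocks $I$ of length at most $\ell$, using at most $T/\ell$ cuts.

Consider a function in the domain of $\mathcal L_{[0,T]}$ that vanishes at each cut together with its derivative. It lies in the domain of $\bigoplus_I\mathcal L_I$, and both operators give it the same image. So the two resolvents at $ir$ differ by an operator of rank at most $2NT/\ell$ and norm at most $2/r$. By (4.2),
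$$w_{[0,T]}\le\sum_Iw_I+4NT/\ell\le MNT\ell r^{1/4}+4NT/\ell ,$$
which proves (4.6).

**(c) From $i\delta$ to $i\rho$.** The function $\mathsf d(z)=\det Y(T;z)$ is entire of order at most $1/2$, and its zeros $z_j$ are real. Let $\lambda$ be a zero, and let $m=\dim\ker Y(T;\lambda)$.

As $s\to0$, exactly $N-m$ singular values of $Y(T;\lambda+is)$ stay away from zero. By (4.3), the others are at least a constant times $|s|$. So the zero has order at most $m$. On the other hand, $u\mapsto Y(\cdot\,;\lambda)u$ embeds the kernel into the $\lambda$-eigenspace of $\mathcal L_{[0,T]}$. Hence the $z_j$, counted with multiplicity, are among the eigenvalues of this operator.

Hadamard's factorization and (4.6) now give
$$\log\frac{|\mathsf d(i\delta)|}{|\mathsf d(i\rho)|}=\sum_j\int_\rho^\delta\frac{r\,dr}{z_j^2+r^2}\le\int_\rho^\delta w_{[0,T]}(H,r)\frac{dr}r\le CNT\delta^{1/8}.$$
We conclude with (4.5). ∎

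### 4.3 Counting slow trajectories

The *diameter* of a set of pairs refers to the distance $\|x-x'\|_{[0,T]}$. We use repeatedly that a ball of radius $R$ in $\mathbb R^d$ can be split into at most $(1+4R/s)^d$ cells of diameter at most $s$.

**Lemma 4.3.** *For $r\le1/2$, the admissible $\theta$-slow pairs can be split into at most*
$$C_{T,r}\exp\big(CN(\log(1/r)+\theta T/r)\big)$$
*sets of diameter at most $r$.*

*Proof.* The curve $Z=(x,\dot x)$ lies in the ball of radius $2K$ of $\mathbb R^{2N}$. It is $2K$-Lipschitz and has length at most $\theta T$. Let $\zeta=r/20$. Fix a maximal $\zeta$-separated set $\Lambda\subset\mathbb R^{2N}$ and a time grid of mesh $\zeta/(2K)$.

We follow $Z$ with a marker in $\Lambda$, which starts at a point nearest to $Z(0)$. At each grid time, the marker is kept if it is within $3\zeta$ of $Z$. Otherwise it moves to a point of $\Lambda$ nearest to $Z$. The marker is then always within $4\zeta$ of $Z$. So two pairs with the same history of markers are at distance at most $8\sqrt2\,\zeta\le r$.

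The curve travels at least $2\zeta$ before each move, so there are at most $\theta T/(2\zeta)$ moves. Each has length at most $5\zeta$, and thus at most $11^{2N}$ possible destinations. There are at most $(1+6K/\zeta)^{2N}$ initial markers. The number of choices for the times of the moves does not depend on $N$. ∎

Set $\gamma=1/(4\alpha+32)$, so that $\gamma\le1/32$ and $\gamma(\alpha+3)/2\le1/8$.

**Lemma 4.4.** *There exists $r_*=r_*(\alpha,K,M)\in(0,1/2]$ such that the following holds for every integer $T\ge1$ and every $r\in[\eta,r_*]$. Let $\mathcal Y$ be a set of admissible $(M,\eta)$-non-resonant pairs, any two of which satisfy*
$$\|x-x'\|_{[0,T]}\le r,\qquad|x(T)-x'(T)|\le r^2,\qquad\sup|\mu-\mu'|\le r^2 .$$
*Then $\mathcal Y$ can be split into at most $\exp(CNTr^\gamma\log(1/r))$ sets of diameter at most $r^{3/2}$.*

*Proof.* Fix $(x,\mu)\in\mathcal Y$, with Hessian $H$. Let $\ell=\lfloor r^{-\gamma}\rfloor$. Split $[0,T]$ into blocks of length at most $\ell$, using at most $T/\ell$ cuts. Let $\Pi_I$ be the spectral projection of $\mathcal L_I(H)$ on $[-r^{1/4},r^{1/4}]$. By non-resonance,
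$$\sum_I\operatorname{rank}\Pi_I\le2\sum_Iw_I(H,r^{1/4})\le2MNT\ell\,r^{1/16}\le2MNTr^\gamma .$$

For each $(x',\mu')\in\mathcal Y$, record the vectors $x'-x$ and $\dot x'-\dot x$ at every cut, and the vector $\Pi_I(x'-x)\in L^2(m_I)$ for every block. Each of these vectors lies in a ball of radius $r$, and their dimensions add up to at most $CNTr^\gamma$. Split each ball into cells of diameter $r^2$. This produces the announced number of classes.

Let $(x',\mu')$ and $(x'',\mu'')$ lie in the same class, and put $y=x'-x''$. The segment $[x'(t),x''(t)]$ is within $r$ of $x(t)$. Subtracting the two equations therefore gives
$$\ddot y+\frac\alpha t\dot y+Hy=e,\qquad|e|\le Cr^2 . \tag{4.7}$$

On a block $I=[a,b]$, we have $|\dot y(a)|\le r^2$ and $|y(b)|\le r^2$. Let $\chi(t)=y(b)+(t-b)\dot y(a)$, so that $|\chi|\le2\ell r^2$. If $a=0$ then $\dot\chi=0$, and otherwise $t\ge1$ on $I$. Hence $y-\chi$ is in the domain of $\mathcal L_I$, and $|\mathcal L_I(y-\chi)|\le C\ell r^2$. In the norm of $L^2(m_I)$, it follows that
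$$\|(1-\Pi_I)(y-\chi)\|\le C\ell r^{7/4},\qquad\|\Pi_I(y-\chi)\|\le r^2+2\ell r^2 .$$
Thus $\|y\|_{L^2(m_I)}\le C\ell r^{7/4}$.

The density of $m_I$ is at least $\ell^{-1}(2\ell)^{-\alpha}$ on $[a+\frac12,b]$. Applying Lem. 4.1-ii) to (4.7) on each unit block of $I$, we get
$$\|y\|_I\le C\ell^{(\alpha+3)/2}r^{7/4}\le Cr^{13/8}.$$
This is at most $r^{3/2}$ if $r_*$ is small enough. ∎

### 4.4 Proof of Th. 2.3

**Choice of the parameters.** First choose $\delta$ so that $C\delta^{1/8}\le\varepsilon/8$ in Lem. 4.2. Next choose $r_0\le r_*$ so that the scales $r_{j+1}=r_j^{3/2}$ satisfy
$$C\sum_{j\ge0}r_j^\gamma\log(1/r_j)\le\varepsilon/8,$$
with the constant of Lem. 4.4. Then choose $\theta$ so that $(C_\delta+C/r_0)\theta\le\varepsilon/8$, with the constants of Lem. 4.2 and 4.3. None of these choices involves $T$.

Now fix $T$. Iterating Lem. 4.1-i) provides a number $\Gamma=e^{CT}$ such that, for every admissible pair and every $\rho\le1$,
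$$\|Y(T;0)\|\le\Gamma,\qquad\|Y(T;i\rho)-Y(T;0)\|\le\Gamma\rho . \tag{4.8}$$
Suppose that a second admissible pair satisfies $\|x'-x\|_{[0,T]}\le\rho$ and $\sup|\mu'-\mu|\le\rho^2$. Then $x'-x$ solves (4.7) with $|e|\le C\rho^2$. So we may also require that
$$\big|x'(T)-x(T)-Y(T;0)(x'(0)-x(0))\big|\le\Gamma\rho^2 . \tag{4.9}$$
Choose $n\ge1$ so that $\rho=r_n$ satisfies $\rho\le\delta$ and $\Gamma\rho^{2/3}\le1$. Set
$$\beta=r_{n-1}^2=\rho^{4/3},\qquad\eta=\rho^2 .$$

**Partition of $\mathcal X$.** We split $\mathcal X$ in four stages.

1. We fix $\mu$ up to $\eta$ in the uniform norm. The functions $\mu$ are bounded by $K$ and $K^2$-Lipschitz, so the number of classes does not depend on $N$.
2. We fix $x(T)$ up to $\beta$, which gives at most $(5K/\beta)^N$ classes.
3. We apply Lem. 4.3 at the scale $r_0$.
4. We apply Lem. 4.4 at the scales $r_0,\dots,r_{n-1}$.

Each final class has diameter at most $\rho$. For $N$ large enough, the number of classes is at most
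$$(5K/\beta)^N\exp\Big(N\big[1+C\log(1/r_0)+C\theta T/r_0+\varepsilon T/8\big]\Big). \tag{4.10}$$

**Volume of one class.** Fix a pair $(x,\mu)$ in the class, and let $s_1,\dots,s_N$ be the singular values of $Y_0=Y(T;0)$. Suppose that $x(0)+u$ is within $\eta$ of the initial point of a member of the class. Then $|u|\le2\rho$. By (4.8) and (4.9), we also have $|Y_0u|\le\beta+2\Gamma\rho^2\le3\beta$. So $u$ lies in the ellipsoid
$$|Y_0u|^2+\rho^{2/3}|u|^2\le13\beta^2 ,$$
whose volume is $\omega_N(\sqrt{13}\,\beta)^N\prod_j(s_j^2+\rho^{2/3})^{-1/2}$.

Since $\Gamma\rho\le\rho^{1/3}$, Eq. (4.8) gives
$$|\det Y(T;i\rho)|\le\prod_j(s_j+\rho^{1/3})\le2^{N/2}\prod_j(s_j^2+\rho^{2/3})^{1/2}.$$
By Lem. 4.2, the volume of the ellipsoid is therefore at most
$$\omega_N(6\beta)^N\exp\Big(N\big[-7\varepsilon T/8+C_\delta(\theta T+1+\log T)\big]\Big). \tag{4.11}$$

In the product of (4.10) and (4.11), the powers of $\beta$ cancel. What remains is at most
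$$\omega_N\exp\big(N[-5\varepsilon T/8+C_\varepsilon(1+\log T)]\big).$$
This is at most $\omega_Ne^{-\varepsilon NT/2}$ when $T\ge T_0(\alpha,K,M,\varepsilon)$. ∎

## 5. Proofs for Section 3

From now on, constants may depend on $(\alpha,K,L,\sigma,p)$, and on the bound $B$ in Lem. 5.1 and 5.2.

### 5.1 Preliminaries

Let $\mathcal G$ be the event that $|\langle g,u_1\otimes\dots\otimes u_p\rangle|\le C_p\sqrt N$ for all unit vectors $u_1,\dots,u_p$. When $p=2$, we also require that $\|g+g^{\mathsf T}\|\le3\sqrt N$. For $C_p$ large, $\mathcal G$ holds w.o.p. The first condition follows from a net argument. The second follows from $\|g+g^{\mathsf T}\|/\sqrt N\to2\sqrt2$ and Gaussian concentration. On $\mathcal G$, the derivatives of $h_p$ of order at most three are bounded by $C$ on $\Omega$.

**Lemma 5.1.** *Let $I\subset[0,T]$ be a block, let $r\in[\eta,1]$, and assume that $\|H(t)\|,\|H'(t)\|\le B$ on $I$. Then*
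$$|w_I(H,r)-w_I(H',r)|\le C_{T,\eta}\sqrt N\,\sup_{t\in I}\|H(t)-H'(t)\|_{\rm HS}.$$

*Proof.* Let $R,R'$ be the two resolvents at $ir$, and let $V=H-H'$. Then $R-R'=RVR'$. Each resolvent has the form $(D_I+1)^{-1}S$ with $\|S\|\le1+(B+2)/r$.

If $(\psi_k)$ is an orthonormal basis of eigenfunctions of the scalar operator $D_I$, then (4.1) gives
$$\|V(D_I+1)^{-1}\|_{\rm HS}^2=\sum_k(1+\nu_k)^{-2}\int\psi_k^2\,\|V(t)\|_{\rm HS}^2\,dm_I\le CT\sup_t\|V(t)\|_{\rm HS}^2 .$$
The same computation with $V=\mathrm{Id}$ gives $\|R\|_{\rm HS}\le C_{T,\eta}\sqrt N$. We conclude with (4.2) and $|\operatorname{Tr}RVR'|\le\|R\|_{\rm HS}\|VR'\|_{\rm HS}$. ∎

**Lemma 5.2.** *Let $I$ be a block of length $\ell$. Let $H_0$ be a deterministic continuous function with symmetric values and $\|H_0(t)\|\le B$. Let $\phi:I\to[\phi_0,B]$ be continuous, with $\phi_0>0$. Let $G=(W+W^{\mathsf T})/\sqrt N$, where $W$ is an $N\times N$ matrix with independent standard Gaussian entries. For $s\in(0,1]$, let $n(s)$ be the number of eigenvalues of $\mathcal L_I(H_0+\phi G)$ in $(-s,s)$. Then*
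$$\mathbb E\big[n(s)^2\,\mathbf 1_{\|G\|\le3}\big]\le C\ell^2\phi_0^{-2}(sN^2+N).$$

*Proof.* Compress the operator to $E\otimes\mathbb R^N$, where $E$ is spanned by the first $d$ eigenfunctions of $D_I$. As $d\to\infty$, each eigenvalue of the compression converges to the corresponding eigenvalue of the operator, by the min-max principle. By Fatou's lemma, it suffices to treat the compression with constants that do not depend on $d$.

The compression has the form $\mathcal L=A-\Phi\otimes G$, with $A$ deterministic and $\phi_0\le\Phi\le B$. Let $\Pi$ be its spectral projection on $(-s,s)$, of rank $n$. Let $\pi$ be the partial trace of $\Pi$ over $\mathbb R^N$. This is a nonnegative operator on $E$ with trace $n$. By (4.1), the number $\bar n$ of eigenvalues of $\mathcal L$ that are at most $2$ satisfies
$$n\le\bar n\le CN\ell(1+\|G\|).$$

**(a) Integration by parts.** Choose a smooth convex function $\Psi$ with $-1\le\Psi'\le0$, with $\Psi=0$ on $[2s,\infty)$, and with $\Psi''\ge1/(4s)$ on $[-s,s]$. Let $u(W)=\operatorname{Tr}\Psi(\mathcal L)$. Gaussian integration by parts gives
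$$\mathbb E\,\Delta u=\mathbb E\langle W,\nabla u\rangle=-\mathbb E\operatorname{Tr}[\Psi'(\mathcal L)(\Phi\otimes G)]\le B\,\mathbb E[\|G\|\bar n]\le CN\ell . \tag{5.1}$$

**(b) A lower bound on the Laplacian.** In an eigenbasis of $\mathcal L$, the second derivative of $\operatorname{Tr}\Psi$ in a symmetric direction $U$ is
$$\sum_{j,k}\frac{\Psi'(\lambda_j)-\Psi'(\lambda_k)}{\lambda_j-\lambda_k}\,U_{jk}^2\ \ge\ \frac1{4s}\|\Pi U\Pi\|_{\rm HS}^2,$$
where the quotient is read as $\Psi''(\lambda_j)$ when $\lambda_j=\lambda_k$. Up to sign, the direction that corresponds to $W_{ij}$ is $U^{ij}=\Phi\otimes(\mathbf e_i\mathbf e_j^{\mathsf T}+\mathbf e_j\mathbf e_i^{\mathsf T})/\sqrt N$.

Write
$$X=(\Phi^{1/2}\otimes\mathrm{Id})\,\Pi\,(\Phi^{1/2}\otimes\mathrm{Id})=\sum_{i,j}X_{ij}\otimes\mathbf e_i\mathbf e_j^{\mathsf T}.$$
Then $\sum_iX_{ii}=\Phi^{1/2}\pi\Phi^{1/2}$ and $\|X\|_{\rm HS}^2\le B^2n$. Expanding the squares,
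$$\sum_{i,j}\|\Pi U^{ij}\Pi\|_{\rm HS}^2=\frac2N\sum_{i,j}\big(\operatorname{Tr}X_{ii}X_{jj}+\operatorname{Tr}X_{ij}^2\big)\ge\frac2N\big(\phi_0^2\|\pi\|_{\rm HS}^2-B^2n\big).$$
Combining this with (5.1), we get
$$\phi_0^2\,\mathbb E\|\pi\|_{\rm HS}^2\le C\ell(sN^2+N). \tag{5.2}$$

**(c) From $\|\pi\|_{\rm HS}$ to $n$.** When $\|G\|\le3$, we have
$$\operatorname{Tr}(D_I\pi)=\operatorname{Tr}\big[(\mathcal L+H_0+\phi G)\Pi\big]\le(1+4B)\,n .$$
So at least half of the trace of $\pi$ is carried by the eigenfunctions of $D_I$ with $\nu_k\le2(1+4B)$. There are at most $C\ell$ of them. By the Cauchy–Schwarz inequality, $n^2\le C\ell\|\pi\|_{\rm HS}^2$, and we conclude with (5.2). ∎

### 5.2 Proof of Prop. 3.2

Let $\mathcal P$ be the set of all pairs $(x,\mu)$ on $[0,T]$ such that:

- $x$ is $K$-Lipschitz, with values in $\Omega$ in case (E) and in the unit sphere in case (S);
- $\mu$ is bounded by $K$ and $K^2$-Lipschitz.

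This set does not depend on $g$, and it contains all the pairs in the statement. In steps (a) to (c), we fix a pair in $\mathcal P$, a block $I$ of length $\ell$, and $r\in[\eta,1]$. All bounds are uniform in these choices.

**(a) Extracting a Gaussian matrix with a positive profile.** Let $\psi$ be the tensor $\int_Ix(u)^{\otimes(p-2)}du$ divided by its norm, and let $\varphi(v)=\langle\psi,v^{\otimes(p-2)}\rangle$. If $p=2$, then $\varphi\equiv1$.

If $p\ge4$, the path lies on the sphere. Since $p$ is even, $\langle x(t),x(u)\rangle^{p-2}$ is nonnegative. It is at least $2^{2-p}$ when $|t-u|\le1/K$. The norm of the integral is therefore nonzero, and it is at most $\ell$. In both cases,
$$c/\ell\le\varphi(x(t))\le1\qquad(t\in I). \tag{5.3}$$

Decompose $g=g'+\psi\otimes W$ orthogonally. The matrix $W$ has independent standard Gaussian entries and is independent of $g'$. With $G=(W+W^{\mathsf T})/\sqrt N$, we have
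$$h_p(v)=h'(v)+\tfrac12\varphi(v)\langle v,Gv\rangle,$$
where $h'$ depends only on $g'$. The quantities $|\nabla\varphi|$ and $\|\nabla^2\varphi\|_{\rm HS}$ are at most $p^2$ along the path. Hence the Hessian of the pair is
$$H(t)=H_0(t)+\sigma\varphi(x(t))\,G+V(t),\qquad\|V(t)\|_{\rm HS}\le C\|G\|,$$
where $H_0=\nabla^2(f+\sigma h')(x)+\mu\,\mathrm{Id}$ depends only on $g'$.

**(b) A bound with probability $4/5$.** For $N$ large, the event $\mathcal G\cap\{\|G\|\le3\}$ has probability at least $9/10$. On this event, $\sup_I\|H_0\|\le B$ for a constant $B\ge\sigma$.

Condition on any $g'$ for which this bound on $H_0$ holds. Apply Lem. 5.2 with $\phi=\sigma\varphi\circ x$ and $s=\sqrt r$, and then Markov's inequality. For $N\ge1/s$, after removing a further event of probability at most $1/10$, we have
$$n(\sqrt r)\le C\ell^2Nr^{1/4}.$$

For $|\lambda|\ge\sqrt r$, we have $r^2/(\lambda^2+r^2)\le2r/(1+\lambda^2)$. By (4.1), these eigenvalues contribute at most $CN\ell r$ to $w_I(H_0+\phi G,r)$. By Lem. 5.1, adding $V$ changes $w_I$ by at most $C_{T,\eta}\sqrt N$. So for $N\ge N_0(T,\eta)$,
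$$\mathbb P\big[\mathcal G\ \text{ and }\ w_I(H,r)\le M_0N\ell^2r^{1/4}\big]\ge4/5, \tag{5.4}$$
where $M_0$ does not depend on $(T,\eta)$.

**(c) Concentration.** For $v\in\Omega$, the map $g\mapsto\nabla^2h_p(v)$ is $CN^{-1/2}$-Lipschitz into the Hilbert–Schmidt norm. By Lem. 5.1, $g\mapsto w_I(H,r)$ is $C_{T,\eta}$-Lipschitz on $\mathcal G$. Extend it to all tensors with the same Lipschitz constant. By (5.4), the median of the extension is at most $M_0N\ell^2r^{1/4}$. Gaussian concentration then gives
$$\mathbb P\big[\mathcal G\ \text{ and }\ w_I(H,r)>M_0N\ell^2r^{1/4}+\eta N\big]\le e^{-c_{T,\eta}N^2}. \tag{5.5}$$

**(d) Uniformity.** On $\mathcal G$, two pairs of $\mathcal P$ at uniform distance $\zeta$ have Hessians that differ by at most $C\zeta\sqrt N$ in Hilbert–Schmidt norm. By Lem. 5.1, their values of $w_I$ differ by at most $\eta N$ if $\zeta=\zeta(T,\eta)$ is small.

Sampling on a time grid shows that $\mathcal P$ contains a $\zeta$-net with at most $e^{C_{T,\eta}N}$ elements. We sum (5.5) over this net, over the blocks, and over the powers of two in $[\eta,1]$. Since $w_I$ increases with $r$, the proposition follows with $M=2(M_0+2)$. ∎

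### 5.3 Proof of Th. 3.3

We work on $\mathcal G$ and consider a trajectory that stays in $\Omega$ up to time $T$.

**Dissipation.** The energy $\mathcal E=F(x)+\frac12|\dot x|^2$ satisfies
$$\dot{\mathcal E}=-\frac\alpha t|\dot x|^2 . \tag{5.6}$$
The oscillation of $F$ on $\Omega$ is at most $C$. Hence $|\dot x|$, $|\mu|$ and $\int_0^T|\dot x|^2\,dt/t$ are at most $C$. Eq. (3.1) gives $|\dot x(t)|\le Ct$, so $|\ddot x|\le C$. Differentiating the formula for $\mu$ then gives $|\dot\mu|\le C|\dot x|$. Thus Assumption 2.1 holds and the trajectory is admissible, for some $K=K(\alpha,L,\sigma,p)$.

In both cases, $\ddot x=-\frac\alpha t\dot x-\operatorname{grad}F+O(|\dot x|^2)$. The bounded function $b=\langle\nabla F(x),\dot x\rangle$ therefore satisfies
$$|\operatorname{grad}F|^2\le-\dot b+C|\dot x|^2+C/t .$$
Divide by $t$ and integrate by parts. Setting $S=|\dot x|^2+|\ddot x|^2$, we obtain
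$$\int_1^T\big(S+|\operatorname{grad}F|^2\big)\frac{dt}t\le C . \tag{5.7}$$

**Curvature.** Take $M$ from Prop. 3.2. Take $\theta$ and $T_0$ from Th. 2.3, applied with $\varepsilon'=\varepsilon/6$. Let $T'\in[T_0,T]$ be a power of two, and let $\eta$ be the value that Th. 2.3 associates with $T'$.

By Prop. 3.2, w.o.p. all these trajectories are non-resonant on $[0,T']$. Fix such a $g$. Let $\mathcal A$ be the set of initial points whose trajectory is admissible and $\theta$-slow on $[0,T']$ and satisfies $\int_0^{T'}\kappa(H)\ge\varepsilon'T'$.

In case (E), Th. 2.3 gives $\mathbb P(x_0\in\mathcal A\mid g)\le e^{-\varepsilon'NT'/2}$. In case (S), the $\eta$-neighborhood of $\mathcal A$ contains $\{\lambda v:v\in\mathcal A,\ 1-\eta<\lambda\le1\}$. This set has volume $\omega_N(1-(1-\eta)^N)\,\mathbb P(x_0\in\mathcal A\mid g)$. So for $N$ large, the same bound holds with a factor $2$.

The number of values of $T'$ does not depend on $N$. Thus w.o.p., for each of them, either the trajectory is not $\theta$-slow on $[0,T']$, or $\int_0^{T'}\kappa(H)\le\varepsilon'T'$. Since $\kappa(H)\le C$, in both situations
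$$\frac1{T'}\int_0^{T'}\kappa(H)\,dt\le\varepsilon'+\frac C{\theta^2T'}\int_0^{T'}S\,dt .$$
The integral of $\kappa(H)/t$ over $[T'/2,T']$ is at most twice the left-hand side. Moreover,
$$\sum_{T'}\frac1{T'}\int_0^{T'}S\,dt\le2\int_0^T\frac{S\,dt}{\max(t,1)}\le C$$
by (5.7). Summing over $T'$ yields
$$\int_1^T\kappa(H)\frac{dt}t\le2\varepsilon'\log_2T+C_\varepsilon\le\frac\varepsilon2\log T+C_\varepsilon . \tag{5.8}$$

In case (E), $\operatorname{Hess}F=H$. In case (S), $\operatorname{Hess}F$ is the compression of $H-|\dot x|^2\mathrm{Id}$ to $x^\perp$, so interlacing gives $\kappa(\operatorname{Hess}F)\le\kappa(H)+|\dot x|$. By (5.7), $\int_1^T|\dot x|\,dt/t\le C\sqrt{\log T}$. The theorem now follows from (5.7) and (5.8) for $T$ large. ∎

### 5.4 Proof of Cor. 3.5

Let $\sigma\le1$, and let $x(\cdot)$ be the trajectory with $\alpha=3$. On $\mathcal G$, the Hessian of $2|x|^2+h_2$ lies between $\mathrm{Id}$ and $7\,\mathrm{Id}$, so $F(x)\ge\frac\sigma2|x|^2$. Since $f\ge0$, we have $|\nabla f(0)|^2\le2Lf(0)$. Hence $F\le C_L$ on the unit ball, for some $C_L\ge1$ that depends only on $L$.

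By (5.6), the trajectory stays in the ball $\Omega$ of radius $\sqrt{2C_L/\sigma}$. On this ball,
$$|\nabla F-\nabla f|\le7\sqrt{2C_L\sigma},\qquad\|\nabla^2F-\nabla^2f\|\le7\sigma .$$
Choose $\sigma=\sigma(\varepsilon,L)$ small. Apply Th. 3.3 in case (E) to $f+2\sigma|x|^2$, with a larger value of $L$. We obtain $T=T(\varepsilon,L)$ such that w.o.p., at some time $t\le T$,
$$|\nabla f(x(t))|\le\varepsilon/2,\qquad\kappa(\nabla^2f(x(t)))\le\varepsilon^{3/2}/2 . \tag{5.9}$$

It remains to check that the convergence of the scheme to the ODE [22] is uniform in $N$. For $k\ge1$, the velocities $v_k=(x_k-x_{k-1})/\tau$ satisfy $v_{k+1}=\frac{k-1}{k+2}v_k-\tau\nabla F(y_k)$. Hence
$$v_{k+1}=-\tau\sum_{j=1}^k\frac{j(j+1)(j+2)}{k(k+1)(k+2)}\,\nabla F(y_j).$$
The coefficients lie in $[0,1]$ and differ from $(j/k)^3$ by at most $3/k$.

Let $e_k=\max_{j\le k}|x_j-x(j\tau)|$. Then $e_1\le C\tau^2$, and $|y_j-x(j\tau)|\le3e_j+C\tau$. Comparing the sum with the integral (3.1) gives $|v_{k+1}-\dot x(k\tau)|\le C_T(e_k+\tau)$ for $k\tau\le T$. Since $\ddot x$ is bounded,
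$$e_{k+1}\le e_k+C_T\tau(e_k+\tau).$$
So $e_k\le C_T\tau$ for $k\tau\le T$. For $\tau$ small, the corollary follows from (5.9) with $k_*=\lfloor T/\tau\rfloor$. ∎

### 5.5 Proof of Th. 3.6

We use two known results. They are stated for maximization on the sphere of radius $\sqrt N$ in the references, and we give them in our normalization.

**Proposition 5.3.** *Let $p\ge2$ and $\varepsilon>0$.*

i) ([21, Lem. 1.3].) *There exists $\varepsilon'>0$ such that w.o.p., every $\varepsilon'$-approximate local minimum $v$ of $h_p$ on the unit sphere satisfies $h_p(v)\le-E_\infty+\varepsilon$.*

ii) ([10, Th. 1 and Cor. 1.8].) *For each $\Lambda>0$ there exist $c>0$ and $N_0$ such that for $N\ge N_0$, every $\Lambda N^{-1/2}$-Lipschitz map $\mathsf A$ from $(\mathbb R^N)^{\otimes p}$ to the closed unit ball satisfies*
$$\mathbb P\big[h_p(\mathsf A(g))\le-E_\infty-\varepsilon\big]\le e^{-cN}.$$

By Th. 3.3, there exists $T_*$ such that w.o.p., at some time $t_1\le T_*$, the point $x(t_1)$ is an $\varepsilon'$-approximate local minimum and $|\dot x(t_1)|^2\le2\varepsilon$. By i) and (5.6), w.o.p.
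$$h_p(x(t))+\tfrac12|\dot x(t)|^2\le-E_\infty+2\varepsilon\qquad\text{for all }t\ge T_* . \tag{5.10}$$

Now fix $t\ge T_*$ and $x_0$. For $g\in\mathcal G$, the trajectory lies on the sphere and its speed is at most $K$. On the set $\{|x|\le1,\ |\dot x|\le K\}$, the integrand $\nabla F(x)+\mu x$ of (3.1) is $C$-Lipschitz in $(x,\dot x)$ and $CN^{-1/2}$-Lipschitz in $g$. By Gronwall's lemma, $g\mapsto x(t)$ is $C_tN^{-1/2}$-Lipschitz on $\mathcal G$.

Extend this map to all tensors by Kirszbraun's theorem, and project it on the unit ball. Apply ii) and average over $x_0$. This shows that $h_p(x(t))\ge-E_\infty-\varepsilon$ w.o.p. Together with (5.10), it gives
$$|h_p(x(t))+E_\infty|\le2\varepsilon,\qquad|\dot x(t)|^2\le6\varepsilon .$$
Since $\varepsilon$ is arbitrary, the theorem follows. ∎
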